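\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\allowdisplaybreaks

\begin{document}

\title[Log-supercritical NLW without symmetry]{Global well-posedness for the logarithmically energy-supercritical nonlinear wave equation on $\R^4$ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global well-posedness and scattering for the equation $u_{tt}-\Delta u+u^3\log(3+u^2)=0$ on $\R^4$, for large data with no symmetry. This removes the symmetry hypothesis from a theorem of Bulut and Dodson. The logarithm may also be replaced by any finite product $\log\cdot\log\log\cdots$ of iterated logarithms. The main tool is an interaction Morawetz estimate on null hyperplanes, which gives the a priori bound $\|u\|_{L^5_{t,x}}\leq CE^{1/2}$ for a large class of defocusing nonlinearities with no growth restriction.

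An appendix records the resulting bound for the energy-critical equation.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the global theory of the logarithmically energy-supercritical wave equation in four space dimensions requires no symmetry of the data. We study real-valued solutions of
\begin{align*}
\textrm{(NLW)}\quad \left\lbrace\begin{array}{l}u_{tt}-\Delta u+F(u)=0,\quad (t,x)\in \R\times\R^4,\\
(u,u_t)|_{t=0}=(u_0,u_1),\end{array}\right.
\end{align*}
the model case being
\begin{align}
F(u)=u^3\log(3+u^2).\label{model}
\end{align}
Solutions conserve the energy
\begin{align*}
E[u,u_t]=\int_{\R^4}\tfrac12|u_t|^2+\tfrac12|\nabla u|^2+G(u)\,dx,\qquad G(u)=\int_0^uF(v)\,dv.
\end{align*}
The energy-critical nonlinearity is $F(u)=u^3$, for which global regularity and scattering are classical \cite{Gr,SS,Na}. Well above the critical power, regularity fails. Shao, Wei and Zhang \cite{SWZ} recently constructed real-valued blow-up solutions for $F(u)=u^p$, with $p$ odd and large, in every dimension $d\geq4$; see also \cite{CIP}, and \cite{TaoSys} for systems.

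The study of slightly supercritical nonlinearities began with Tao \cite{Tao}, who treated $u^5\log(2+u^2)$ on $\R^3$ for radial data, using the polynomial spacetime bound of Ginibre, Soffer and Velo \cite{GSV}. Shih \cite{Shih} raised the power of the logarithm to $4/3$, again for radial data. Without symmetry, the known spacetime bounds for the critical equation are exponential in a power of the energy \cite{Na,TaoQ}, and they reach only small powers of $\log\log$. Roy treated the factor $(\log\log)^c$ with $c<8/225$ on $\R^3$ \cite{Roy1}, and with $c<4/49$ for the Klein--Gordon equation on $\R^4$ \cite{Roy2}. Colombo and Haffter \cite{CH} allow a power $5+\delta$ on $\R^3$, with $\delta$ depending on the size of the data.

The closest result to ours is due to Bulut and Dodson \cite{BD}. They proved global well-posedness and scattering for \eqref{model} with data in $\tilde H^{5/2}\times H^{3/2}$, where $\tilde H^s:=\dot H^s\cap\dot H^1$, provided that the data depend only on $(|(x_1,x_2,x_3)|,x_4)$, or only on $(|(x_1,x_2)|,|(x_3,x_4)|)$. For radial data they allow $\tilde H^{9/4}\times H^{5/4}$.

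We remove the symmetry assumption and enlarge the class of nonlinearities. Fix an integer $n\geq1$, let $\log_i$ be the $i$-fold iterate of the logarithm, and put
\begin{align*}
\Lambda(u):=\prod_{i=1}^n\log_i(a_n+|u|),\qquad\text{where }\log_na_n=1.
\end{align*}
We take $F(u)=u^3g(u)$, where $g$ is smooth, even, positive, nondecreasing on $[0,\infty)$, and satisfies
\begin{align}
g(u)\leq C\Lambda(u),\qquad |u^kg^{(k)}(u)|\leq Cg(u)\quad(k=1,2,3).\label{hyp}
\end{align}

\begin{theorem}[Log-supercritical NLW on $\R^4$]\label{t.1}
Let $F(u)=u^3g(u)$ be as above, and let $2<s\leq3$. For every $(u_0,u_1)\in\tilde H^s(\R^4)\times H^{s-1}(\R^4)$, \textup{(NLW)} has a unique global solution with $(u,u_t)\in C(\R;\tilde H^s\times H^{s-1})$, and
\begin{align}
\|(u,u_t)\|_{L_t^\infty(\R;\tilde H_x^s\times H_x^{s-1})}+\|F(u)\|_{L^1_t(\R;H^2_x)}\leq C,\label{main}
\end{align}
where $C$ depends only on $g$, $s$ and the norm of the data. The solution scatters in $\tilde H^s\times H^{s-1}$ as $t\to\pm\infty$. It is smooth if the data lie in $C_c^\infty$.
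\end{theorem}

The case $n=1$ includes \eqref{model}, so Theorem \ref{t.1} contains Theorems 1.1--1.3 of \cite{BD}. The case $n=2$ includes $u^3\log(3+u^2)\log\log(16+u^2)$, which those theorems do not cover even for radial data.

The starting point is an a priori estimate which places no restriction on the growth of $F$. It applies, for instance, to every odd power $F(u)=u^p$.

\begin{theorem}[A priori Strichartz bound]\label{t.2}
Let $F\in C^\infty(\R)$ satisfy
\begin{align}
0\leq2G(u)\leq uF(u)\qquad\text{for all }u\in\R.\label{defoc}
\end{align}
If $u:I\times\R^4\to\R$ is a smooth solution of \textup{(NLW)} with data in $C_c^\infty$, then
\begin{align*}
\|u\|_{L^5_{t,x}(I\times\R^4)}\leq CE[u_0,u_1]^{1/2}
\end{align*}
with an absolute constant $C$.
\end{theorem}

In null coordinates the wave equation on $\R^{1+4}$ resembles a family of Schr\"odinger equations on $\R^3$, a point of view going back to Dirac's front form \cite{Di}. We show that, after integration along null lines, the nonlinear equation has exactly the conservation laws needed for the interaction Morawetz argument of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}; see also \cite{PV}. The resulting functional may be viewed as an average, over parallel axes, of the cylindrical Morawetz functional of \cite{BD}. A different interaction functional for the wave equation, defined on time slices in $\R^{1+3}$, was used by Dodson \cite{Do}.

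Theorem \ref{t.2} alone does not suffice for \eqref{model}, since the usual Gronwall argument loses too many powers of the logarithm. Our second ingredient is that the interaction Morawetz density also controls the transfer of energy to high frequencies. Roughly, a wave of energy $h$ cannot carry half of its energy across a frequency range on which $\int\frac{d\nu}{\nu\Lambda(\nu)}\gg h$. We iterate this statement, discarding a negligible free wave at each step, in the spirit of Bourgain's induction on energy \cite{Bo}. As in \cite{Roy1}, the whole argument runs inside a bootstrap on the size of the solution.

Two natural questions remain open here. We do not treat $g=\log^c$ with $c>1$, and we do not claim that \eqref{hyp} is sharp. Nor do we treat the non-radial problem on $\R^3$, since the sign in our Morawetz identity needs at least three transverse dimensions.

\subsection*{Outline}
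Section \ref{s.2} collects standard estimates. Section \ref{s.3} contains the interaction Morawetz estimate and the proof of Theorem \ref{t.2}. The frequency transfer estimate is proved in Section \ref{s.4}, and Theorem \ref{t.1} in Section \ref{s.5}. The appendix treats the energy-critical equation.

\section{Preliminaries}\label{s.2}

We write $\Box=\partial_t^2-\Delta$ and $u[t]=(u(t),u_t(t))$. A \emph{free wave} is a solution of $\Box z=0$. Let $P_{\leq N}$, for real $N>0$, be the Fourier multiplier with symbol $\varphi(\xi/N)$, where $\varphi$ is smooth and radial, $0\leq\varphi\leq1$, $\varphi=1$ on $\{|\xi|\leq1\}$, and $\varphi=0$ on $\{|\xi|\geq2\}$. Put $P_{>N}=1-P_{\leq N}$ and $P_N=P_{\leq N}-P_{\leq N/2}$.

\subsection{Linear estimates}
We use the following Strichartz estimate on $\R^4$ (see \cite{KT}):
\begin{align}
\|\nabla_{t,x}v\|_{L^\infty_tL^2_x}+\|v\|_{L^2_tL^8_x}+\|v\|_{L^3_tL^6_x}\lesssim\|v[t_0]\|_{\dot H^1\times L^2}+\|\Box v\|_{L^1_tL^2_x}.\label{str}
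\end{align}
The frequency-localized dispersive estimate $\|P_Ne^{it|\nabla|}f\|_{L^\infty}\lesssim N^{5/2}|t|^{-3/2}\|f\|_{L^1}$ gives
\begin{align}
\Big\|P_N\frac{\sin(t|\nabla|)}{|\nabla|}f\Big\|_{L^\infty}\lesssim N^{1/2}|t|^{-3/2}\|\nabla f\|_{L^1}.\label{disp}
\end{align}
By H\"older's inequality,
\begin{align}
\|v\|_{L^3_tL^6_x}\leq\|v\|_{L^2_tL^8_x}^{4/9}\|v\|_{L^5_{t,x}}^{5/9},\qquad
\|v\|_{L^3_tL^6_x}\leq\|v\|_{L^2_tL^8_x}^{2/3}\|v\|_{L^\infty_tL^4_x}^{1/3}.\label{interp}
\end{align}

\subsection{The nonlinearity and the local theory}
Let $F$ be as in Theorem \ref{t.1}. Then
\begin{align*}
|F^{(k)}(u)|\lesssim|u|^{3-k}g(u)\quad(0\leq k\leq3),\qquad 0\leq4G(u)\leq uF(u),
\end{align*}
so \eqref{defoc} holds. Also $G$ is even and convex, $g(2u)\lesssim g(u)$, and $G(2u)\lesssim G(u)$. Hence $G(u+v)\lesssim G(u)+G(v)$. By Jensen's inequality,
\begin{align}
\int G(Qf)\,dx\lesssim\int G(f)\,dx\label{jensen}
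\end{align}
whenever $Q$ is one of the operators $P_{\leq N}$ or a difference of two of them.

For $2<s\leq3$ we have $\tilde H^s\subset L^4\cap L^\infty$ and $\nabla\tilde H^s\subset H^1\subset L^4$. It follows that $F:\tilde H^s\to H^2$ is Lipschitz on bounded sets. Thus (NLW) is locally well-posed in $\tilde H^s\times H^{s-1}$, and a solution continues as long as this norm stays bounded. Data in $C_c^\infty$ give solutions which are smooth, and compactly supported in $x$, throughout their lifespan.

\section{An interaction Morawetz estimate on null hyperplanes}\label{s.3}

In this section $F$ is any smooth function satisfying \eqref{defoc}, and all implicit constants are absolute. We allow a forcing term, which will be needed later.

Let $J=[a,b]$ and $w\in C^\infty(J;\mathcal S(\R^4))$, and put
\begin{align*}
f:=\Box w+F(w),\qquad \cE:=E[w[a]]+\|f\|_{L^1_tL^2_x(J\times\R^4)}^2.
\end{align*}
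Let $z_a,z_b$ be the free waves with $z_a[a]=w[a]$ and $z_b[b]=w[b]$. The \emph{free extension} $\phi$ of $w$ equals $z_a$ for $t<a$, $w$ for $t\in J$, and $z_b$ for $t>b$. Thus $\Box\phi=1_J(t)(f-F(\phi))$. Since $G\geq0$, the energy identity gives
\begin{align}
\sup_{t\in J}E[w[t]]+\|\nabla_{t,x}\phi\|_{L^\infty_tL^2_x}^2\lesssim\cE.\label{energy}
\end{align}

Fix a unit vector $\omega\in\R^4$. Introduce coordinates $(\tau,\sigma,y)\in\R\times\R\times\omega^\perp$, with $\omega^\perp\cong\R^3$, by
\begin{align*}
t=\tau+\sigma,\qquad x=y+(\tau-\sigma)\omega.
\end{align*}
Then $\partial_\sigma=\partial_t-\omega\cdot\nabla$, $\Box=\partial_\tau\partial_\sigma-\Delta_y$, and $dt\,dx=2\,d\tau\,d\sigma\,dy$. Each pair $(\tau,y)$ labels a null line. On a slice $\{t=\mathrm{const}\}$ we have $dx=2\,d\tau\,dy$. Define
\begin{align*}
\rho(\tau,y):=\int_\R\phi_\sigma^2\,d\sigma,\qquad m(\tau,y):=\int_\R\phi^2\,d\sigma,\qquad A(\tau,y):=\sup_\sigma|\phi|.
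\end{align*}
These are finite, since $\phi$ and $\nabla_{t,x}\phi$ are $O(|t|^{-3/2})$. From $\phi^2\leq\int|\phi\phi_\sigma|\,d\sigma$ we get
\begin{align}
A^4\leq\rho m.\label{agmon}
\end{align}

\begin{proposition}\label{p.mor}
For every $\omega$, we have $\displaystyle\iint\rho\,m\,d\tau\,dy\lesssim\cE^2$.
\end{proposition}

\begin{proof}
Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$, and put $\psi=\chi(t/R)\phi$, where $J\subset[-R,R]$. Then
\begin{align}
\psi_{\tau\sigma}=\Delta_y\psi-1_JF(\psi)+\tilde f,\qquad \tilde f=1_Jf+2R^{-1}\chi'(t/R)\phi_t+R^{-2}\chi''(t/R)\phi.\label{null}
\end{align}
Since $\mathcal S(\R^4)\subset\dot H^{-1}$, we have $\phi\in L^\infty_tL^2_x$. So for large $R$,
\begin{align}
\|\tilde f\|_{L^1_tL^2_x}+\|\nabla_{t,x}\psi\|_{L^\infty_tL^2_x}\lesssim\cE^{1/2}.\label{ftilde}
\end{align}
By Fatou's lemma it suffices to prove the estimate with $\rho$ and $m$ formed from $\psi$, as we now assume. The function $\psi$ is $C^1$, piecewise smooth in $t$, compactly supported in $t$, and Schwartz in $x$. This justifies the integrations by parts below. In the rest of this proof, $\nabla$, $\Delta$ and $\partial_j$ act on $y$, and repeated indices are summed.

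\emph{Conservation laws.} Put
\begin{align*}
p=-\int\psi_\sigma\nabla\psi\,d\sigma,\quad \Pi_{jk}=\int\partial_j\psi\,\partial_k\psi\,d\sigma,\quad W=\int1_J\big(\psi F(\psi)-2G(\psi)\big)d\sigma.
\end{align*}
By \eqref{defoc}, $W\geq0$. Let $\Gamma(\tau,y)=2G(\psi)|_{t=a}-2G(\psi)|_{t=b}$, with the values taken on the line $(\tau,y)$. Multiplying \eqref{null} by $2\psi_\sigma$ and integrating in $\sigma$ gives
\begin{align}
\partial_\tau\rho=-2\nabla\cdot p+q,\qquad q=\Gamma+2\int\tilde f\psi_\sigma\,d\sigma.\label{mass}
\end{align}
Multiplying it by $2\psi_\tau$ and integrating in $\sigma$ and $y$ gives
\begin{align*}
\frac{d}{d\tau}\iint|\nabla\psi|^2+2\cdot1_JG(\psi)\,d\sigma\,dy=\int\Gamma\,dy+2\iint\tilde f\psi_\tau\,d\sigma\,dy.
\end{align*}
By \eqref{energy} and \eqref{ftilde}, $\|\Gamma\|_{L^1_{\tau,y}}+\|\tilde f\nabla_{t,x}\psi\|_{L^1_{t,x}}\lesssim\cE$. Integrating the last two identities from $\tau=-\infty$, and applying Cauchy--Schwarz to $p$, we obtain
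\begin{align}
\|q\|_{L^1_{\tau,y}}+\|\rho\|_{L^\infty_\tau L^1_y}+\|p\|_{L^\infty_\tau L^1_y}\lesssim\cE.\label{flux}
\end{align}

Next, an integration by parts in $\sigma$ shows that $\partial_\tau p_j=\int\psi\,\partial_j\psi_{\tau\sigma}-\psi_{\tau\sigma}\partial_j\psi\,d\sigma$. We insert \eqref{null} and use
\begin{align*}
\psi\,\partial_j\Delta\psi-\Delta\psi\,\partial_j\psi&=-2\partial_k(\partial_j\psi\,\partial_k\psi)+\tfrac12\partial_j\Delta(\psi^2),\\
\psi\,\partial_jF(\psi)-F(\psi)\partial_j\psi&=\partial_j\big(\psi F(\psi)-2G(\psi)\big).
\end{align*}
The result is
\begin{align}
\partial_\tau p_j=-2\partial_k\Pi_{jk}+\tfrac12\partial_j\Delta m-\partial_jW+e_j,\qquad e=\nabla\int\tilde f\psi\,d\sigma-2\int\tilde f\nabla\psi\,d\sigma.\label{mom}
\end{align}

\emph{The interaction functional.} Define
\begin{align*}
\mathcal M(\tau)=\iint\rho(\tau,y')\,p(\tau,y)\cdot\frac{y-y'}{|y-y'|}\,dy\,dy'.
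\end{align*}
Let $H$ be the Hessian of $|y|$ on $\R^3$. It is even and positive semidefinite, with trace $2/|y|$, and $\Delta(2/|y|)=-8\pi\delta$. From \eqref{mass} and \eqref{mom},
\begin{align*}
\mathcal M'={}&2\iint H_{jk}(y-y')\big[\rho(y')\Pi_{jk}(y)-p_j(y)p_k(y')\big]dy\,dy'\\
&+4\pi\int\rho\,m\,dy+2\iint\frac{\rho(y')W(y)}{|y-y'|}\,dy\,dy'+\mathcal R,
\end{align*}
where
\begin{align*}
\mathcal R=\iint\big[q(y')p(y)+\rho(y')e(y)\big]\cdot\frac{y-y'}{|y-y'|}\,dy\,dy'.
\end{align*}
For $\eta\in\R^3$, Cauchy--Schwarz gives $(p\cdot\eta)^2\leq\rho\,\Pi_{jk}\eta_j\eta_k$. Hence
\begin{align*}
2\big(p(y)\cdot\eta\big)\big(p(y')\cdot\eta\big)\leq\big[\rho(y')\Pi_{jk}(y)+\rho(y)\Pi_{jk}(y')\big]\eta_j\eta_k.
\end{align*}
Diagonalizing $H(y-y')$ and symmetrizing in $y,y'$, we see that the first term in $\mathcal M'$ is nonnegative. So is the term containing $W$.

In $\mathcal R$, we integrate the first part of $e$ by parts and use Hardy's inequality $\||y-y'|^{-1}\psi\|_{L^2_y}\leq2\|\nabla\psi\|_{L^2_y}$. This gives
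\begin{align*}
|\mathcal R|\lesssim\|q\|_{L^1_y}\|p\|_{L^1_y}+\|\rho\|_{L^1_y}\int\|\tilde f\|_{L^2_y}\|\nabla\psi\|_{L^2_y}\,d\sigma.
\end{align*}
Thus $\int|\mathcal R|\,d\tau\lesssim\cE^2$, by \eqref{ftilde} and \eqref{flux}. Since $\mathcal M(\tau)\to0$ as $\tau\to\pm\infty$, integration in $\tau$ finishes the proof.
\end{proof}

\begin{corollary}\label{c.L5}
We have $\|\phi\|_{L^5(\R\times\R^4)}\lesssim\cE^{1/2}$.
\end{corollary}

\begin{proof}
Let $\omega_1,\dots,\omega_4$ be the standard basis of $\R^4$, and let $\omega_5=-\omega_4$. The five null vectors $(1,-\omega_i)$ form a basis of $\R^{1+4}$. In the corresponding linear coordinates, the function $A_i$ associated with $\omega_i$ is independent of the $i$th coordinate, and $|\phi|\leq A_i$. The Loomis--Whitney inequality \cite{LW}, followed by \eqref{agmon} and Proposition \ref{p.mor}, gives
\begin{equation*}
\int_{\R^5}|\phi|^5\leq\int_{\R^5}\prod_{i=1}^5A_i\lesssim\prod_{i=1}^5\|A_i\|_{L^4(\R^4)}\lesssim\cE^{5/2}.\qedhere
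\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.2}]
By finite speed of propagation, $u$ is compactly supported in $x$. Apply Corollary \ref{c.L5} with $w=u$ and $f=0$ on compact subintervals of $I$.
\end{proof}

\section{Transfer of energy to high frequencies}\label{s.4}

From now on $g$ is as in Theorem \ref{t.1}. Let $M$ be a large parameter, which will bound the amplitude of the solution, and put
\begin{align*}
\mu:=\Lambda(M),\qquad\lambda:=\exp\big((\log\mu)^2\big).
\end{align*}
For large $M$, any fixed power of $\mu$ is smaller than any fixed positive power of $\lambda$. We use this repeatedly.

Fix a smooth, odd, nondecreasing function $\theta$ which is the identity on $[-1,1]$ and equals $2$ on $[3,\infty)$. In this section and in Sections \ref{s.51}--\ref{s.53}, we replace $g(u)$ by $g(M\theta(u/M))$. This does not change $F$ on $[-M,M]$, and it preserves the hypotheses on $g$ with constants independent of $M$. In addition, we now have
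\begin{align*}
g(u)\lesssim\mu\qquad\text{for all }u\in\R.
\end{align*}

\begin{proposition}\label{p.transfer}
Given $h_0\geq1$, there is a constant $C_1$ such that the following holds for all large $M$. Let $J=[a,b]$ with $|J|\leq1$, and let $w\in C^\infty(J;\mathcal S)$ and $f=\Box w+F(w)$ satisfy
\begin{align*}
E[w[a]]\leq h,\qquad\|f\|_{L^1_tL^2_x}\leq\lambda^{-1/4},\qquad\text{where }\lambda^{-1/2}\leq h\leq h_0.
\end{align*}
Suppose that $w[a]$ has Fourier support in $\{|\xi|\leq N\}$, with $N\geq1$. Let $K\geq N'>\lambda^2N$, and put
\begin{align*}
Q:=P_{\leq K}-P_{\leq N'/2},\qquad\Theta:=\int_{\lambda N}^{N'/\lambda}\frac{d\nu}{\nu\Lambda(\nu)}.
\end{align*}
Then
\begin{align*}
E[Qw[b]]\leq C_1\Big(\frac{h^2}{\Theta}+\lambda^{-1/4}\Big).
\end{align*}
\end{proposition}

\begin{proof}
We use the notation of Section \ref{s.3}, with $\omega=\pm(0,0,0,1)$. Note that $\cE\leq2h$. Implicit constants may depend on $g$ and $h_0$. Fix $\delta$ with
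\begin{align}
\lambda N\leq\delta^{-1}\leq N'/\lambda.\label{range}
\end{align}

\emph{Step 1: an identity for the high-frequency energy.} Put
\begin{align*}
\cP(v)=\frac12\int_{\R^4}v_\sigma^2+|\nabla_yv|^2\,dx.
\end{align*}
This is the linear energy of $v$ minus $\int v_t\,\omega\cdot\nabla v\,dx$, so $\frac{d}{dt}\cP(v)=\int\Box v\,v_\sigma\,dx$. Let $v^\alpha$ denote the translate of $v$ by $\alpha$ in the variable $\sigma$. Fix a smooth even probability density $k$ supported in $[-1,1]$, and let $k_\delta=\delta^{-1}k(\cdot/\delta)$. For a free wave $z$ define
\begin{align*}
\cP_\delta(z)=\frac12\int k_\delta(\alpha)\,\cP(z^\alpha-z)\,d\alpha.
\end{align*}
Write $z=\operatorname{Re}e^{i(t-b)|\nabla|}\zeta$ and $\kappa=|\xi|-\omega\cdot\xi$. Translation by $\alpha$ multiplies $\hat\zeta$ by $e^{i\alpha\kappa}$. By Plancherel's theorem,
\begin{align}
\|z[t]\|_{\dot H^1\times L^2}^2\approx\int|\xi|^2|\hat\zeta|^2d\xi,\qquad
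\cP_\delta(z)\approx\int|\xi|\,\kappa\min(1,\delta\kappa)^2|\hat\zeta|^2d\xi.\label{symbol}
\end{align}
In particular $\cP_\delta(z_a)\lesssim(\delta N)^2\leq\lambda^{-2}$.

Apply the formula for $\frac{d}{dt}\cP$ to $v=\phi^\alpha-\phi$, and integrate over all $t$. We get
\begin{align*}
\cP(z_b^\alpha-z_b)-\cP(z_a^\alpha-z_a)=\iint\Box\phi\;\partial_\sigma(2\phi-\phi^\alpha-\phi^{-\alpha})\,dx\,dt.
\end{align*}
Now average in $\alpha$, and let $\bar\phi$ be the convolution of $\phi$ with $k_\delta$ in $\sigma$. By \eqref{energy}, the contribution of $f$ is $O(\lambda^{-1/4})$. Hence
\begin{align}
\cP_\delta(z_b)\leq2\iint\cT\,d\tau\,dy+C\lambda^{-1/4},\qquad
\cT:=-\int_{\sigma_a}^{\sigma_b}F(\phi)\,\partial_\sigma(\phi-\bar\phi)\,d\sigma,\label{ident}
\end{align}
where $\sigma_a=a-\tau$ and $\sigma_b=b-\tau$.

\emph{Step 2: estimates on one null line.} Fix a line $(\tau,y)$ on which $\phi\not\equiv0$, and put
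\begin{align*}
\delta_0=\Big(\frac m\rho\Big)^{1/2},\qquad\tilde\phi=\frac1\delta\int_{\sigma_b}^{\sigma_b+\delta}\phi\,d\sigma,\qquad B=\int_{\sigma_a-\delta}^{\sigma_a}|\phi_\sigma|\,d\sigma.
\end{align*}
Choose $c>0$ with $cG(u-v)\leq G(u)+G(v)$ for all $u,v$. To keep track of the potential energy, we estimate
\begin{align*}
\cT^*:=\cT+cG\big(\phi(\sigma_b)-\tilde\phi\big).
\end{align*}

Both $\|\phi-\bar\phi\|_{L^\infty_\sigma}$ and $|\phi(\sigma_b)-\tilde\phi|$ are at most $(\delta\rho)^{1/2}$, and $\|\phi-\bar\phi\|_{L^2_\sigma}\leq\delta\rho^{1/2}$. Integrating by parts in $\cT$ and using \eqref{agmon}, we find that for $\delta\leq\delta_0$,
\begin{align}
|\cT^*|\lesssim g(A)\Big(A^3(\delta\rho)^{1/2}+A^2\delta\rho+(\delta\rho)^2\Big)\lesssim g(A)\,\rho m\,(\delta/\delta_0)^{1/2}.\label{small}
\end{align}

On the other hand, $\cT=G(\phi(\sigma_a))-G(\phi(\sigma_b))+\int_{\sigma_a}^{\sigma_b}F(\phi)\bar\phi_\sigma\,d\sigma$. By the choice of $c$,
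\begin{align*}
\cT^*\leq G(\phi(\sigma_a))+G(\tilde\phi)+\int_{\sigma_a}^{\sigma_b}|F(\phi)|\,|k_\delta'*\phi|\,d\sigma.
\end{align*}
The value $\phi(\sigma_a)$ differs by at most $B$ from the mean of $\phi$ over $[\sigma_a-\delta,\sigma_a]$, and $\|k_\delta'\|_{L^1}\lesssim\delta^{-1}$. So the inequalities of H\"older and Young give, on every line,
\begin{align}
\cT^*\leq Cg(A)\,\delta^{-1}\int_{\sigma_a-\delta}^{\sigma_b+\delta}\phi^4\,d\sigma+C\mu B^4.\label{large}
\end{align}
Note also that $\delta^{-1}\int\phi^4d\sigma\leq\delta^{-1}A^2m\leq\rho m\,\delta_0/\delta$.

\emph{Step 3: integration over the lines.} By Bernstein's inequality,
\begin{align*}
\|B\|_{L^4_{\tau,y}}\lesssim\delta\|\nabla_{t,x}z_a\|_{L^\infty_tL^4_x}\lesssim\delta N\leq\lambda^{-1}.
\end{align*}
By \eqref{agmon} and Proposition \ref{p.mor}, the set of lines with $A>\delta^{-2}$ has measure $O(\delta^8)$. On these lines we use \eqref{large}. Since $|J|+2\delta\leq3$, H\"older's inequality and Corollary \ref{c.L5} bound the total contribution of its first term by a multiple of
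\begin{align*}
\mu\delta^{-1}\|\phi\|_{L^5_{t,x}}^4\,\delta^{8/5}\lesssim\mu\delta^{3/5}\leq\lambda^{-1/4}.
\end{align*}
On the remaining lines $g(A)\lesssim\Lambda(\delta^{-2})\lesssim\Lambda(\delta^{-1})$. There we use \eqref{small} if $\delta\leq\delta_0$, and \eqref{large} otherwise. Put
\begin{align*}
\mathcal I(\delta)=\sum_{\omega=\pm(0,0,0,1)}\iint\rho m\,\min\Big(\frac\delta{\delta_0},\frac{\delta_0}\delta\Big)^{1/2}d\tau\,dy.
\end{align*}
Regarded as a function on the slice $\{t=b\}$, the mean $\tilde\phi$ is
\begin{align*}
\tilde w(x):=\frac1\delta\int_0^\delta z_b(b+\alpha,x-\alpha\omega)\,d\alpha.
\end{align*}
Combining the above with \eqref{ident}, we have shown that for both choices of $\omega$,
\begin{align}
\cP_\delta(z_b)+\int G(w(b)-\tilde w)\,dx\lesssim\Lambda(\delta^{-1})\mathcal I(\delta)+\lambda^{-1/4}.\label{both}
\end{align}

\emph{Step 4: conclusion.} The symbol of $Q$ is supported where $|\xi|\geq N'/2\geq\lambda/(2\delta)$. For each $\xi$, one of the two choices of $\omega$ has $\kappa\geq|\xi|$. By \eqref{symbol}, $\|Qw[b]\|_{\dot H^1\times L^2}^2$ is therefore bounded by a multiple of the sum of the two quantities $\cP_\delta(z_b)$.

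For the potential energy, fix one $\omega$, and write $z_b=\operatorname{Re}e^{i(t-b)|\nabla|}\zeta$. Then $\tilde w$ is the real part of a Fourier multiplier applied to $\zeta$, with symbol $\eta$ satisfying $|\eta|\leq\min(1,2/(\delta\kappa))$. The component $\xi_y$ of $\xi$ in $\omega^\perp$ satisfies $|\xi_y|^2\leq2|\xi|\kappa$. Thus on the support of the symbol of $Q$,
\begin{align*}
|\xi_y|^2|\eta|^2\leq4|\xi|/\delta\leq8|\xi|^2/\lambda.
\end{align*}
Hence $\|\nabla_yQ\tilde w\|_{L^2}\lesssim\lambda^{-1/2}$, while $\|\nabla Q\tilde w\|_{L^2}\lesssim1$. Rescaling each variable separately in Sobolev's inequality gives $\|v\|_{L^4}^4\lesssim\prod_{i=1}^4\|\partial_iv\|_{L^2}$, so $\|Q\tilde w\|_{L^4}^4\lesssim\lambda^{-3/2}$. By \eqref{jensen},
\begin{align*}
\int G(Qw(b))\,dx\lesssim\int G(w(b)-\tilde w)\,dx+\mu\lambda^{-3/2}.
\end{align*}

In view of \eqref{both}, for every $\delta$ in the range \eqref{range} we have
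\begin{align*}
E[Qw[b]]\lesssim\Lambda(\delta^{-1})\mathcal I(\delta)+\lambda^{-1/4}.
\end{align*}
Integrate over that range against $d\delta/(\delta\Lambda(\delta^{-1}))$, a measure of total mass $\Theta$. Since $\int_0^\infty\mathcal I(\delta)\,d\delta/\delta\lesssim h^2$ by Fubini's theorem and Proposition \ref{p.mor}, the result follows.
\end{proof}

\section{Proof of Theorem \ref{t.1}}\label{s.5}

We first take data in $C_c^\infty$. In this section implicit constants depend only on $g$, $s$ and an upper bound for $\|(u_0,u_1)\|_{\tilde H^s\times H^{s-1}}$, and $M$ is large in terms of these quantities. In particular $E[u_0,u_1]\lesssim1$. Let $[0,T_0]$ lie in the lifespan of $u$, and make the bootstrap assumption
\begin{align}
\|u\|_{L^\infty([0,T_0]\times\R^4)}\leq M.\label{boot}
\end{align}
Then $u$ also solves the equation with the truncated nonlinearity of Section \ref{s.4}. We will improve $M$ to $M/2$ in \eqref{boot}. Spacetime norms are taken over $[0,T_0]\times\R^4$ unless another time interval is indicated.

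Let $u_{\rm lin}$ be the free wave with data $(u_0,u_1)$. Since $s>2$,
\begin{align}
\|P_{>K}u_{\rm lin}\|_{L^\infty_tL^4_x}\lesssim K^{-1}.\label{lin}
\end{align}

\subsection{Polynomial bounds and good times}\label{s.51}

\begin{lemma}\label{l.poly}
We have $\|u\|_{L^2_tL^8_x}^2+\|F(u)\|_{L^1_tL^2_x}\lesssim\mu^3$ and $\|u\|_{L^3_tL^6_x}^3\lesssim\mu^2$.
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$. By Theorem \ref{t.2}, we can divide $[0,T_0]$ into $O(\mu^3)$ intervals on which $\|u\|_{L^5_{t,x}}\leq\epsilon\mu^{-3/5}$. On each of them, \eqref{str}, \eqref{interp} and conservation of energy give
\begin{align*}
\|u\|_{L^2_tL^8_x}\lesssim1+\mu\|u\|_{L^3_tL^6_x}^3\lesssim1+\epsilon^{5/3}\|u\|_{L^2_tL^8_x}^{4/3}.
\end{align*}
By continuity, $\|u\|_{L^2_tL^8_x}\lesssim1$ and $\mu\|u\|_{L^3_tL^6_x}^3\lesssim1$ on each interval. Now sum over the intervals.
\end{proof}

The next lemma finds a time from which the very high frequencies evolve harmlessly under the free flow. The splitting of Duhamel's formula into a distant and a recent past is standard; see \cite{TaoQ,Do}.

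\begin{lemma}\label{l.good}
Let $T\leq T_0$ and $0<r\leq\min(T,1)$. There is $b\in[T-r,T-r/2]$ such that the free wave $v$ with $v[b]=u[b]$ satisfies
\begin{align*}
\sup_{t\geq b}\|P_{>K}v(t)\|_{L^4_x}\leq\lambda^{-1},\qquad\text{where }K=\lambda^{10}/r.
\end{align*}
\end{lemma}

\begin{proof}
Put $\ell=r\lambda^{-2}$. By Lemma \ref{l.poly} and the pigeonhole principle, there is an interval $[b-\ell,b]\subset[T-r,T-r/2]$ on which $\|F(u)\|_{L^1_tL^2_x}\lesssim\mu^3\lambda^{-2}$. Write $v=u_{\rm lin}+v_1+v_2$, where $v_1$ and $v_2$ are the Duhamel integrals over $[0,b-\ell]$ and $[b-\ell,b]$. By the energy estimate and Sobolev's inequality, $\|v_2(t)\|_{L^4}\lesssim\mu^3\lambda^{-2}$.

We have $\|\nabla F(u)\|_{L^1_x}\lesssim\mu\|u\|_{L^4_x}^2\|\nabla u\|_{L^2_x}\lesssim\mu$. So \eqref{disp} gives, for $t\geq b$,
\begin{align*}
\|P_Nv_1(t)\|_{L^\infty}\lesssim\mu N^{1/2}\ell^{-1/2}.
\end{align*}
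Also $\|P_Nv_1(t)\|_{L^2}\lesssim\mu^3N^{-1}$ by Lemma \ref{l.poly}. Hence $\|P_Nv_1(t)\|_{L^4}\lesssim\mu^2(N\ell)^{-1/4}$. Summing over $N=2K,4K,\dots$ gives $\|P_{>K}v_1(t)\|_{L^4}\lesssim\mu^2\lambda^{-2}$. Together with \eqref{lin}, this proves the lemma.
\end{proof}

\subsection{Induction on the energy}\label{s.52}

\begin{proposition}\label{p.high}
There is $N_*$ with $1\leq N_*\leq M^{1/4}$ such that $\|P_{>N_*}u\|_{L^\infty_tL^4_x}\lesssim\mu^{-5}$.
\end{proposition}

\begin{proof}
\emph{Choice of scales.} By \eqref{jensen}, there is $1\leq h_0\lesssim1$ such that $E[P_{\leq K}u[t]]\leq h_0$ for all $K$ and $t$. Let $C_1$ be the constant in Proposition \ref{p.transfer}. Put $h_j=2^{-j}h_0$, and let $j_*$ be the first index with $h_{j_*}\leq\mu^{-10}$. Thus $j_*\lesssim\log\mu$. Since $\int^\infty\frac{d\nu}{\nu\Lambda(\nu)}=\infty$, we may define frequencies $N_j$ by
\begin{align}
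N_0=\exp\big((\log\mu)^4\big),\qquad\int_{\lambda^{13}N_j}^{N_{j+1}/\lambda}\frac{d\nu}{\nu\Lambda(\nu)}=4C_1h_j.\label{scales}
\end{align}
Set $N_*=N_{j_*}$. Using $\Lambda(N_0)\geq(\log\mu)^4$, we get
\begin{align*}
\int_{N_0}^{N_*}\frac{d\nu}{\nu\Lambda(\nu)}\leq8C_1h_0+\frac{14j_*\log\lambda}{\Lambda(N_0)}\lesssim1.
\end{align*}
On the other hand, $\mu\leq(\log M)^2$, so $\log_2N_0\lesssim\log_3M$. Therefore, as $M\to\infty$,
\begin{align*}
\int_{N_0}^{M^{1/4}}\frac{d\nu}{\nu\Lambda(\nu)}\gtrsim\log_{n+1}(M^{1/4})-\log_{n+1}N_0\longrightarrow\infty.
\end{align*}
It follows that $N_*\leq M^{1/4}$.

\emph{The inductive claim.} Fix $T\in[0,T_0]$, and put $r_j=(\lambda N_j)^{-1}$ and $K_j=\lambda^{11}N_j$. Let $C_2$ be a large absolute constant. We claim that for each $0\leq j\leq j_*$ there is a time $t_j$ with
\begin{align*}
\max(0,T-r_j)\leq t_j\leq\max(0,T-r_j/2),
\end{align*}
and a decomposition $u=z_j+w_j$, where $z_j$ is a free wave with Schwartz data, such that
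\begin{enumerate}
\item[(a)] $\|P_{>N_j}z_j(t)\|_{L^4_x}\leq C_2^{j+1}\lambda^{-1}$ for $t\in[t_j,T]$;
\item[(b)] $E[w_j[t_j]]\leq h_j$, and $w_j[t_j]$ has Fourier support in $\{|\xi|\leq2K_j\}$.
\end{enumerate}

We first show that these properties make $w_j$ an approximate solution on $[t_j,T]$. By (b) and conservation of energy, $\|z_j[t_j]\|_{\dot H^1\times L^2}\lesssim1$. We estimate $P_{\leq N_j}z_j$ by Bernstein's inequality, and $P_{>N_j}z_j$ by \eqref{str}, \eqref{interp} and (a). Since $C_2^{j+1}\leq\mu^{O(1)}$, this gives
\begin{align*}
\|z_j\|_{L^3_tL^6_x([t_j,T])}\lesssim(r_jN_j)^{1/3}+(C_2^{j+1}\lambda^{-1})^{1/3}\leq\mu^{O(1)}\lambda^{-1/3}.
\end{align*}
The error $f_j=\Box w_j+F(w_j)=F(u-z_j)-F(u)$ satisfies $|f_j|\lesssim\mu|z_j|(u^2+z_j^2)$. So Lemma \ref{l.poly} yields
\begin{align}
\|f_j\|_{L^1_tL^2_x([t_j,T])}\leq\mu^{O(1)}\lambda^{-1/3}\leq\lambda^{-1/4}.\label{error}
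\end{align}

\emph{Proof of the claim.} Whenever $T\leq r_j$, we take $t_j=0$ and $z_j=u_{\rm lin}$. Then $w_j[0]=0$, and (a) follows from \eqref{lin}.

If $T>r_0$, let $t_0$ and $v$ be given by Lemma \ref{l.good} with $r=r_0$, and put $z_0=P_{>K_0}v$. Then (a) holds, and $w_0[t_0]=P_{\leq K_0}u[t_0]$ satisfies (b).

Now suppose that the claim holds for some $j<j_*$, and that $T>r_{j+1}$. Let $t_{j+1}$ and $v$ be given by Lemma \ref{l.good} with $r=r_{j+1}$. Since $r_{j+1}<r_j/2$, we have $t_{j+1}>t_j$. Put
\begin{align*}
Q=P_{\leq K_{j+1}}-P_{\leq N_{j+1}/2},\qquad z_{j+1}=(1-Q)v+Qz_j.
\end{align*}
The supports of the symbols show that
\begin{align*}
P_{>N_{j+1}}z_{j+1}=P_{>N_{j+1}}\big(P_{>K_{j+1}}v+QP_{>N_j}z_j\big).
\end{align*}
The projections are uniformly bounded on $L^4$, so (a) holds for $j+1$ if $C_2$ is large enough.

Next, $w_{j+1}[t_{j+1}]=Qw_j[t_{j+1}]$ has the required Fourier support. By (b) and \eqref{error}, we may apply Proposition \ref{p.transfer} to $w_j$ on $[t_j,t_{j+1}]$, with $h=h_j$, $N=\lambda^{12}N_j$ and $N'=N_{j+1}$. By \eqref{scales}, $\Theta=4C_1h_j$. Since $h_j>\mu^{-10}$,
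\begin{align*}
E[w_{j+1}[t_{j+1}]]\leq\tfrac14h_j+C_1\lambda^{-1/4}\leq h_{j+1}.
\end{align*}
This proves the claim.

Finally, take $j=j_*$. By (b), \eqref{error} and \eqref{energy}, $\|\nabla w_{j_*}(T)\|_{L^2}\lesssim\mu^{-5}$. Sobolev's inequality and (a) then give $\|P_{>N_*}u(T)\|_{L^4}\lesssim\mu^{-5}$. Since $N_*$ does not depend on $T$, the proposition follows.
\end{proof}

\subsection{Closing the bootstrap}\label{s.53}

By \eqref{interp}, Bernstein's inequality, Lemma \ref{l.poly} and Proposition \ref{p.high},
\begin{align*}
\|P_{>N_*}u\|_{L^3_tL^6_x}^2\lesssim\mu^2\mu^{-10/3}=\mu^{-4/3},\qquad\|P_{\leq N_*}u\|_{L^2_tL^\infty_x}^2\lesssim\mu^3N_*.
\end{align*}
Consider the finite quantity
\begin{align*}
Y=\|\nabla^2u\|_{L^\infty_tL^2_x}+\|\nabla u\|_{L^2_tL^8_x}+\|\nabla u\|_{L^3_tL^6_x}.
\end{align*}
We apply \eqref{str} to $\nabla u$, and use $|\nabla F(u)|\lesssim\mu\big(|P_{\leq N_*}u|^2+|P_{>N_*}u|^2\big)|\nabla u|$. This gives
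\begin{align*}
Y&\lesssim1+\mu\|P_{\leq N_*}u\|_{L^2_tL^\infty_x}^2\|\nabla u\|_{L^\infty_tL^2_x}+\mu\|P_{>N_*}u\|_{L^3_tL^6_x}^2\|\nabla u\|_{L^3_tL^6_x}\\
&\lesssim\mu^4N_*+\mu^{-1/3}Y.
\end{align*}
Hence $Y\lesssim\mu^4N_*$. Since $W^{1,8}(\R^4)\subset L^\infty$, we also have $\|u\|_{L^2_tL^\infty_x}\lesssim\mu^4N_*$. Therefore
\begin{align*}
\|\nabla^2F(u)\|_{L^1_tL^2_x}\lesssim\mu\|u\|_{L^2_tL^\infty_x}^2\|\nabla^2u\|_{L^\infty_tL^2_x}+\mu\|u\|_{L^3_tL^6_x}\|\nabla u\|_{L^3_tL^6_x}^2\lesssim\mu^{13}N_*^3.
\end{align*}
We combine this with Lemma \ref{l.poly} and the energy estimate. As $s\leq3$ and $N_*\leq M^{1/4}$, we obtain
\begin{align}
\|(u,u_t)\|_{L^\infty_t(\tilde H^s_x\times H^{s-1}_x)}+\|F(u)\|_{L^1_tH^2_x}\lesssim\mu^{13}M^{3/4}.\label{final}
\end{align}
Since $\tilde H^s\subset L^\infty$ and $\mu\leq(\log M)^2$, it follows that $\|u\|_{L^\infty_{t,x}}\leq M/2$ once $M$ is large enough. The required size of $M$ does not depend on $T_0$.

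\subsection{Conclusion}

Fix such an $M$, large enough that also $\|u_0\|_{L^\infty}\leq M/2$. By continuity, \eqref{boot} and \eqref{final} hold throughout the forward lifespan. Hence the solution exists for all $t\geq0$. Time reversal then gives \eqref{main} for data in $C_c^\infty$.

Now approximate general data in $\tilde H^s\times H^{s-1}$ by data in $C_c^\infty$. The corresponding solutions obey \eqref{main} uniformly. Since $F:\tilde H^s\to H^2$ is Lipschitz on bounded sets, Gronwall's inequality shows that they converge on compact time intervals. The limit is a global solution satisfying \eqref{main}, and it is unique by the local theory. Finally, $F(u)\in L^1_t(\R;H^2_x)$, so Duhamel's formula gives free waves $u_\pm$ with $\|u[t]-u_\pm[t]\|_{\tilde H^s\times H^{s-1}}\to0$ as $t\to\pm\infty$. This completes the proof of Theorem \ref{t.1}.\qed

\appendix
\section{The Strichartz norm for the energy-critical (NLW)}

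For $F(u)=u^3$ and axially symmetric data, the appendix of \cite{BD} bounds the $L^5_{t,x}$ norm by a multiple of $E^{21/10}$. Theorem \ref{t.2} removes the symmetry assumption and gives the same exponent as for the linear equation.

\begin{proposition}
Let $F(u)=u^3$. For all $(u_0,u_1)\in\dot H^1(\R^4)\times L^2(\R^4)$, the solution of \textup{(NLW)} satisfies
\begin{align*}
\|u\|_{L^5_{t,x}(\R\times\R^4)}\leq CE[u_0,u_1]^{1/2}
\end{align*}
with an absolute constant $C$.
\end{proposition}

\begin{proof}
For data in $C_c^\infty$, combine Theorem \ref{t.1}, with $g=1$, and Theorem \ref{t.2}. The proof of Lemma \ref{l.poly}, with $\mu$ replaced by $1$, bounds the $L^3_tL^6_x$ norm of such a solution in terms of its energy. Given two such solutions, divide $\R$ into boundedly many intervals on which both are small in $L^3_tL^6_x$, and apply \eqref{str} to their difference. This shows that the solution map is Lipschitz from bounded sets in $\dot H^1\times L^2$ to $L^\infty_t(\dot H^1_x\times L^2_x)\cap L^3_tL^6_x$. The general case follows by density and Fatou's lemma.
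\end{proof}

\end{document}
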